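# Approximate subhomogeneity is not a local property, even with the ideal property

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $C^*$-algebra is ASH if it is an inductive limit of subhomogeneous algebras. We prove that an inductive limit of ASH algebras need not be ASH. In particular, local approximation by subhomogeneous subalgebras does not produce an inductive limit decomposition. This already happens with two-dimensional local spectra, and for $\mathcal Z$-stable algebras of real rank zero. Moreover, no other local condition characterizes the class: the ASH algebras form a complete analytic set, and no Borel class lies between AH and ASH. Finally, for every $n$ we construct a $\mathcal Z$-stable algebra with the ideal property and finitely many ideals which is a limit of noncommutative CW complexes of dimension $n$, but not of smaller dimension.

## §1. Introduction

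A $C^*$-algebra is *subhomogeneous* if its irreducible representations have bounded finite dimension. An *ASH algebra* is the limit of a sequence of subhomogeneous algebras. It is an *AH algebra* if the terms can be taken to be finite direct sums of algebras $PM_k(C(X))P$. An algebra is *locally subhomogeneous* if each finite subset lies arbitrarily close to a subhomogeneous subalgebra. It has the *ideal property* if every ideal is generated by projections, as happens for instance in real rank zero.

Jiang [J], building on [DG] and [GJLP], proved that an AH algebra with the ideal property and no dimension growth is a limit of subhomogeneous algebras with spectra of dimension at most two. This led to the classification in [GJL]. The proof does two things. It lowers the dimension of the local spectra, and it turns approximate factorizations into a genuine inductive system. One would like to do both with subhomogeneous building blocks, since the AH class is too small even in real rank zero [AEGL].

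The second step raises a basic question: *is every separable locally subhomogeneous algebra ASH?* The analogous statement for AF algebras is Bratteli's theorem [Bra]. The answer is also positive for approximation by one-dimensional noncommutative CW (NCCW) complexes, which are semiprojective ([ELP], [Lo]), and for simple unital $\mathcal Z$-stable algebras [EGLN]. Dadarlat and Eilers [DE] showed that the AH class is not closed under inductive limits, by an obstruction specific to homogeneous blocks. To our knowledge the question for ASH algebras has remained open; the two classes are used side by side in [ENST] and [EGLN].

In this paper we show that both steps fail for ASH algebras.

* There is an inductive limit of AH algebras with two-dimensional local spectra which is not ASH. There is also a $\mathcal Z$-stable inductive limit of ASH algebras which has real rank zero and is not ASH (Theorem 3.1).
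* The ASH algebras form a complete analytic set, even among $\mathcal Z$-stable algebras of real rank zero. No class between AH and ASH is Borel (Theorem 3.3 and Corollary 3.4).
* For $\mathcal Z$-stable ASH algebras with the ideal property, the least dimension of the NCCW building blocks can be any positive integer (Theorem 3.5).

Tikuisis [Ti] proved the failure of dimension reduction for $C(X)$ tensored with a UHF algebra, where the primitive ideal space is $X$ itself. Our algebras in Theorem 3.5 have finitely many ideals, and their decomposition rank is at most two by [ENST].

The obstruction in the first two results is elementary. In any subhomogeneous decomposition, a Bott class eventually has rank zero in every finite-dimensional representation, and this condition is open. On the other hand, a homomorphism into an AF algebra can send the Bott class to the class of a nonzero projection.

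Several ingredients are borrowed. The Bott class as an obstruction to perturbation goes back to Voiculescu [V], and AF embeddings which do not kill it to [EL] and [DL]. Algebras of convergent sequences with constrained limit are a familiar source of examples in this subject (cf. [DE]). Our inductive limits are variants of Goodearl's [Go]. Disc-shaped blocks similar to those in 2.7 were used by Liu and Zhang [LZ] to build an extension of real rank zero with nonzero index map.

We do not decide whether every simple locally subhomogeneous algebra is ASH, or every one of stable rank one.

Section 2 contains the obstruction and the building blocks. Section 3 contains the proofs of the main theorems.

## §2. Preparation

**2.1.** All algebras under study are separable. We write $\mathcal K$ for the compact operators and $U$ for the UHF algebra $M_{2^\infty}$. An algebra which absorbs $U$ is $\mathcal Z$-stable.

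A *decomposition* of $A$ is an increasing sequence $(A_n)$ of subhomogeneous subalgebras with dense union. An algebra is ASH exactly when it has a decomposition. If $I$ is an ideal, then the algebras $A_n\cap I$ form a decomposition of $I$, and the images of the $A_n$ form one of $A/I$. Ideals and quotients will always carry these induced decompositions.

An *NCCW complex* of dimension at most $d$ is an algebra $C^d$ obtained as follows [ELP]. The algebra $C^0$ is finite-dimensional. The algebra $C^k$ is the pullback of the restriction $C(\mathbb D^k,F_k)\to C(S^{k-1},F_k)$ and a homomorphism $C^{k-1}\to C(S^{k-1},F_k)$, with $F_k$ finite-dimensional. The spectrum is a disjoint union of cells. The $k$-skeleton is closed, and the $k$-cells are open in it.

We use two facts about AF algebras.

* **(AF1)** [Ell] If $A$ and $B$ are AF and $B$ is stable, every positive homomorphism $K_0(A)\to K_0(B)$ is induced by a homomorphism $A\to B$, unique up to approximate unitary equivalence. If both algebras are stable, an order isomorphism is induced by an isomorphism. If instead both are unital, a positive map preserving the class of the unit is induced by a unital homomorphism.
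* **(AF2)** [Br] An extension of an AF algebra by an AF algebra is AF.

**2.2.** Call $x\in K_0(C)$ *null* if $\pi_*(x)=0$ for every homomorphism $\pi:C\to M_k$ and every $k$. It suffices to test irreducible representations. Homomorphisms send null classes to null classes.

Given a decomposition $(A_n)$ of $A$, let $N(A)\subset K_0(A)$ be the subgroup consisting of the images of the null classes of the $A_n$. It depends on the decomposition. Quotient maps send $N(A)$ into $N(A/I)$.

Call $x\in K_0(A)$ *doubly supported* if there are ideals $J_+,J_-$ with $J_+\cap J_-=0$ such that $x$ lies in the images of both $K_0(J_+)$ and $K_0(J_-)$. This notion does not refer to a decomposition. The Bott class of $C(S^2)$ is doubly supported, by the two open hemispheres.

**Lemma 2.3.** *Let $(A_n)$ be a decomposition of $A$.*

1. *$N(A)$ does not contain the class of a nonzero projection in $A\otimes\mathcal K$.*
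2. *$N(A)$ contains every doubly supported class.*
3. *Let $I_1\subset I_2\subset\cdots$ be ideals and $I=\overline{\bigcup I_k}$. If the image of $x\in K_0(A)$ belongs to $N(A/I)$, then its image belongs to $N(A/I_k)$ for all large $k$.*

*Proof.* (1) Otherwise, by continuity of $K_0$, some nonzero projection over some $A_n$ has a null class. But this projection is nonzero in some irreducible representation of $A_n$.

(2) For large $n$, the class is represented by an element of $K_0(A_n)$ which comes from both $K_0(A_n\cap J_+)$ and $K_0(A_n\cap J_-)$. Each irreducible representation of $A_n$ vanishes on one of these two ideals.

(3) For large $n$, the class $x$ is represented by some $x_n\in K_0(A_n)$ whose image in $K_0(A_n/(A_n\cap I))$ is null. Fix such an $n$. If the assertion fails, then for infinitely many $k$ there is an irreducible representation $\pi_k$ of $A_n$ which vanishes on $A_n\cap I_k$ and has $(\pi_k)_*(x_n)\neq0$.

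The dimensions of the $\pi_k$ are bounded. Passing to a subsequence, we may assume that they have the same dimension and converge pointwise to a homomorphism $\pi$. For $a\in A_n\cap I$ we have $\|\pi_k(a)\|\le\|a+I_k\|\to0$. Hence $\pi$ vanishes on $A_n\cap I$, and $\pi_*(x_n)=0$. Close projections have equal rank, so $(\pi_k)_*(x_n)=0$ for large $k$. This is a contradiction. ∎

**2.4.** Let $Y$ be a compact metric space and $y=(y_m)_{m\ge0}$ a sequence in $Y$. Let $G(Y,y)$ be the limit of the algebras $G_m=C(Y,M_{2^m})$ under the embeddings
$$f\mapsto f\oplus f(y_m).$$
If every tail of $y$ is dense, then $G(Y,y)$ is simple and has real rank zero [Go]. If $Y$ is a connected finite complex, the connecting maps double ranks and act as the identity on reduced $K$-theory.

Suppose that $Y$ is a wedge of $k\ge0$ two-spheres and that every tail of $y$ is dense. Then $K_1(G(Y,y))=0$ and
$$K_0(G(Y,y))=\mathbb Z[\tfrac12]\oplus\mathbb Z^k .$$
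The positive cone consists of $0$ and the elements with strictly positive first coordinate, so this is a simple dimension group. Elliott and Gong [EG] proved that simple AH algebras of real rank zero, with local spectra of dimension at most three, are classified by their scaled ordered $K$-groups. Together with [EHS], this shows that **$G(Y,y)$ is AF**.

**2.5.** We next construct subalgebras of $G(X,y)$ with a prescribed finite lattice of ideals.

Let $\Sigma$ be a finite partially ordered set. Suppose that the compact metric space $X$ is partitioned into nonempty sets $X_\sigma$, $\sigma\in\Sigma$, such that each $U_\sigma=\bigcup_{\tau\ge\sigma}X_\tau$ is open. Suppose also that every tail of $y$ contains a dense subset of every $X_\sigma$.

Fix $m_0$ with $2^{m_0}>|\Sigma|$. Choose nonzero orthogonal projections $p^0$ and $p^\sigma$, $\sigma\in\Sigma$, in $M_{2^{m_0}}$ with sum $1$. We will define such projections at every stage $m\ge m_0$. Given them at stage $m$, put $q^\tau=p^0+\sum_{\sigma\le\tau}p^\sigma$ and
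$$D_m=\{f\in G_m:\ \text{for each }\sigma,\text{ on }X\setminus U_\sigma\text{ the function } f\text{ commutes with }p^\sigma\text{ and }p^\sigma f\text{ is constant}\}.$$
When $U_\sigma\ne X$, denote this constant by $a_\sigma(f)$. For $t\in X_\tau$ put $\rho_t(f)=q^\tau f(t)$. Then
$$f(t)=\rho_t(f)+\sum_{\sigma\not\le\tau}a_\sigma(f)\qquad(t\in X_\tau).\tag{2.1}$$

If $y_m\in X_\tau$, define the projections of stage $m+1$ by
$$p^\tau\oplus q^\tau,\qquad p^\sigma\oplus p^\sigma\ \ (\sigma\not\le\tau),\qquad p^\sigma\oplus0\ \ (\sigma<\tau),\qquad p^0\oplus0 .$$
By (2.1), the connecting map sends $D_m$ into $D_{m+1}$. Let $D=\overline{\bigcup D_m}\subset G(X,y)$.

Suppose that $X$ is a finite CW complex and each $X_\sigma$ is a union of open cells. Then $D_m$ is an NCCW complex of dimension $\dim X$. Its cells are the cells of $X$, carrying the representations $\rho_t$, together with the points $a_\sigma$. Indeed, on the boundary of a cell in $X_\tau$, formula (2.1) expresses $q^\tau f$ through representations belonging to cells of lower dimension.

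Let $X_\sigma^+$ be the one-point compactification of $X_\sigma$ if $U_\sigma\neq X$, and let $X_\sigma^+=X_\sigma$ otherwise.

**Lemma 2.6.** *The ideals of $D$ correspond, by a lattice isomorphism $\Omega\mapsto J(\Omega)$, to the upward closed subsets of $\Sigma$. Each ideal is generated by one projection. The subquotient $J(\{\tau\ge\sigma\})/J(\{\tau>\sigma\})$ has a full corner which is a matrix algebra over $G(X_\sigma^+,y')$, for a sequence $y'$ with dense tails.*

*Proof.* The algebra $D_m$ contains the constant functions with values in $p^\sigma M_{2^m}p^\sigma$. It also contains the functions $gb$ with $g\in C_0(U_\tau)$ and $b\in q^\tau M_{2^m}q^\tau$. Hence the $\rho_t$ and $a_\sigma$ are irreducible. By (2.1), they are all the irreducible representations of $D_m$. Say that $a_\sigma$, and $\rho_t$ for $t\in X_\sigma$, have *type* $\sigma$. The recursion gives:

$(*)$ A representation of $D_{m+1}$ of type $\sigma$ restricts on $D_m$ to a sum of representations of types $\le\sigma$, one of which has the same name as the given one.

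For upward closed $\Omega$, let $J_m(\Omega)$ be the common kernel of the representations whose type is not in $\Omega$. By $(*)$, $J_{m+1}(\Omega)\cap D_m=J_m(\Omega)$. Put $J(\Omega)=\overline{\bigcup J_m(\Omega)}$. The projection $\sum_{\sigma\in\Omega}p^\sigma$ of stage $m_0$ is nonzero exactly in the representations with type in $\Omega$. By $(*)$ this remains true at all later stages, so the projection generates $J(\Omega)$. The map $\Omega\mapsto J(\Omega)$ is therefore injective and preserves the lattice operations.

Let $I$ be any ideal. Suppose that $f\in I\cap D_m$ is nonzero in a representation of type $\sigma$. If that representation is $\rho_t$, choose $m'\ge m$ with $y_{m'}\in X_\sigma$ and $\rho_{y_{m'}}(f)\ne0$. If it is $a_\sigma$, choose $m'\ge m$ with $y_{m'}\notin U_\sigma$. In both cases, at stage $m'+1$ the element $f$ has a nonzero constant block under $p^\sigma$. Thus $\rho_t(f)\ne0$ for all $t\in U_\sigma$. Once $y$ has afterwards visited each $X_\tau$ with $\tau\geq\sigma$, the element $f$ is nonzero in every representation of type $\ge\sigma$. Hence $I\supset J(\{\tau\ge\sigma\})$. It follows that $I=J(\Omega)$, where $\Omega$ is the set of types on which some $I\cap D_m$ is nonzero.

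For the last assertion, cut the subquotient by the image of the projection $p^\sigma$ of stage $m_0$. At stage $m$, this image acts in the representations of type $\sigma$ as a nonzero constant subprojection of the current $p^\sigma$. So it is full. The corner consists of all continuous matrix functions on $X_\sigma^+$, the value at $\infty$ being given by $a_\sigma$. The connecting map of the corners is

* $f\mapsto f\oplus f(y_m)$ if $y_m\in X_\sigma$;
* $f\mapsto f\oplus f(\infty)$ if $y_m\notin U_\sigma$;
* the identity otherwise.

The evaluation points have dense tails. ∎

**2.7.** Partition $S^2$ into the equator and the two open hemispheres, the equator being the least of the three. Fix a point $*$ on the equator. For $i=0,1,2,\dots$ choose sequences $y^i$ in $S^2$, each satisfying the density condition of 2.5, such that for each $m$ at most one of the points $y^i_m$ differs from $*$.

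Let $G^i=G(S^2,y^i)$, with stages $G^i_m$. Each $G^i$ is AF. Let $\beta=(0,1)\in K_0(G^i)$ be the Bott class. We will use two choices of a unital subalgebra $D^i=\overline{\bigcup_m D^i_m}$ of $G^i$, with $D^i_m\subset G^i_m$ for $m\ge2$.

* **Case I.** $D^i=D^i_m=G^i_0=C(S^2)$.
* **Case II.** $D^i$ is the algebra of 2.5 for this partition.

**Lemma 2.8.** *In both cases the $D^i_m$ are two-dimensional NCCW complexes, and there is a doubly supported class in $K_0(D^i)$ whose image in $K_0(G^i)$ is $\beta$. In Case II, $D^i$ has real rank zero.*

*Proof.* Case I is clear. In Case II, let $J_\pm$ be the ideals belonging to the two hemispheres, so that $J_+\cap J_-=0$. Choose a rank one projection $e_0\le p^0$ at stage $m_0$. The homomorphism $g\mapsto ge_0$ from $C(S^2)$ to $D^i$ sends functions vanishing off an open hemisphere into the corresponding ideal. The image of the Bott class is the required class.

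By Lemma 2.6 and 2.4, the algebras $J_\pm$ and $D^i/(J_++J_-)$ have full corners of real rank zero, and hence have real rank zero [BP]. At each stage the quotient is a matrix algebra over the equator. Its $K_0$-group is generated by a constant projection, which lifts to $D^i_m$. So $K_0(D^i)$ maps onto the $K_0$-group of the quotient. By [BP, 3.14 and 3.15], $D^i$ has real rank zero. ∎

We denote the doubly supported class by $\beta$ as well.

**2.9.** For $l\ge1$, let $\delta_0,\dots,\delta_{l-1}$ be the standard basis of $\mathbb Z^l$, and put $\mathbf 1=\sum\delta_i$. Give $\Gamma_l=\mathbb Z[\frac12]\oplus\mathbb Z^l$ the positive cone
$$\{(t,v):t>0\}\cup\{(0,n\mathbf 1):n\ge0\}.$$
The next lemma provides $l$ Bott classes whose sum is positive. By Lemma 2.3(1), they cannot all belong to the subgroup $N$ of one decomposition. The lemma shows that any $l-1$ of them can be accommodated.

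**Lemma 2.10.** *For each $l\ge1$ there are a stable AF algebra $L_l$ with $K_0(L_l)=\Gamma_l$ and a homomorphism*
$$\theta_l:G^0\oplus\cdots\oplus G^{l-1}\to L_l$$
*which sends the class $\beta$ of $G^i$ to $(0,\delta_i)$, with the following property.*

*For each $j<l$ there is a decomposition $(L_{l,j,m})_m$ of $L_l$ by finite direct sums of matrix algebras over points and wedges of two-spheres. If $C=F\oplus\bigoplus_{i\ne j}G^i_m$ with $F\subset G^j$ finite-dimensional, then $\theta_l|_C$ is a pointwise limit of homomorphisms, each of which has its range in some $L_{l,j,m'}$.*

*Proof.* Fix $j$. Let $Y\subset\prod_{i<l,\,i\ne j}S^2$ be the wedge of the factors at $*$. It is a point if $l=1$. By the choice in 2.7, the points $w_m=(y^i_m)_{i\ne j}$ belong to $Y$, and every tail of $w$ is dense in $Y$. Adjoin an isolated point $o$, and put
$$E=G(Y\sqcup\{o\},w).$$
The functions supported at $o$ form an ideal isomorphic to $\mathcal K$, with quotient $G(Y,w)$. By 2.4 and (AF2), $E$ is AF.

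A $K_0$-class at stage $m$ is determined by its rank $r$ on $Y$, its reduced part $v\in\mathbb Z^{l-1}$, and its rank $r+n$ at $o$. The connecting map doubles $r$ and fixes $v$ and $n$. So $K_0(E)$ consists of the triples $(t,v,n)$, where $t=r/2^m$. Such a triple is positive exactly when $t>0$, or when $t=0$, $v=0$ and $n\ge0$. Regard $v$ as a combination of the $\delta_i$ with $i\ne j$. Then
$$(t,v,n)\mapsto(t,v+n\mathbf 1)$$
is an order isomorphism $K_0(E)\to\Gamma_l$.

In particular, there is a stable AF algebra $L_l$ with ordered group $\Gamma_l$. By (AF1), choose $\theta_l$ inducing $(t,n)\mapsto(t,n\delta_i)$ on the $i$-th summand. Neither choice involves $j$. Again by (AF1), we may identify $L_l$ with $M_l(E\otimes\mathcal K)$ compatibly with the order isomorphism above. Let $L_{l,j,m}=M_l(E_m\otimes M_m)$, where $E_m$ is the $m$-th stage of $E$.

For $i\ne j$, extend the $i$-th coordinate map $Y\to S^2$ by $o\mapsto*$. It sends $w_m$ to $y^i_m$. It therefore induces a homomorphism $\theta'_i:G^i\to E\subset E\otimes\mathcal K$ which maps $G^i_m$ into $E_m$ and induces $(t,n)\mapsto(t,n\delta_i)$. By (AF1), choose $\theta'_j:G^j\to E\otimes\mathcal K$ inducing $(t,n)\mapsto(t,n\delta_j)$.

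The homomorphism $\theta'=\operatorname{diag}(\theta'_0,\dots,\theta'_{l-1})$ has the required approximation property. Indeed, only $\theta'_j|_F$ has to be perturbed, within its own diagonal corner, and $F$ is finite-dimensional. By (AF1), $\theta_l$ and $\theta'$ are approximately unitarily equivalent. The unitaries can be approximated by unitaries in the unitizations of the $L_{l,j,m}$. So $\theta_l$ has the property too. ∎

The following form of the approximate intertwining argument is standard.

**Lemma 2.11.** *Let $\mathcal C$ be a nonempty family of subalgebras of $A$. Suppose that for every $C\in\mathcal C$, all finite sets $F\subset C$ and $F'\subset A$, and every $\varepsilon>0$, there are $C'\in\mathcal C$ and a homomorphism $\psi:C\to C'$ such that*
$$\|\psi(a)-a\|<\varepsilon\ \ (a\in F),\qquad \operatorname{dist}(b,C')<\varepsilon\ \ (b\in F').$$
*Then $A$ is the limit of a sequence of members of $\mathcal C$.*

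*Proof.* Choose $\psi_n:C_n\to C_{n+1}$ inductively with $\varepsilon=2^{-n}$. Let $F'$ consist of the first $n$ terms of a dense sequence in $A$. Let $F$ contain the images in $C_n$ of all approximants chosen so far, and of the first $n$ terms of dense sequences in $C_1,\dots,C_n$.

For $a\in C_k$, the images of $a$ in the later $C_n$ converge in $A$. Their limits define a homomorphism $\varinjlim C_n\to A$. It is isometric because the $C_n$ are subalgebras of $A$, and it has dense range. ∎

**2.12.** For ideals $I$ and $I'$, the Mayer–Vietoris boundary map is the composition
$$K_*(I+I')\to K_*((I+I')/I')=K_*(I/(I\cap I'))\to K_{*+1}(I\cap I').$$
Given ideals $J_0,\dots,J_n$, put
$$I_k=J_0\cap\cdots\cap J_k,\qquad I_k'=J_0\cap\cdots\cap J_{k-1}\cap(J_{k+1}+\cdots+J_n)\qquad(0\le k<n).$$
For $k<n-1$ we have $I_k\cap I_k'=I_{k+1}+I'_{k+1}$. So the $n$ boundary maps compose to a map
$$\partial:K_0(J_0+\cdots+J_n)\to K_n(J_0\cap\cdots\cap J_n).$$
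It is natural for homomorphisms which respect the ideals.

**Lemma 2.13.** *Let $C$ be an NCCW complex of dimension less than $n$. If each $J_i\subset C$ is generated by projections, then $\partial=0$.*

*Proof.* The rank of a projection is constant on each cell. Hence the spectra of all the subquotients in 2.12 are unions of cells.

For a locally closed union of cells $Z$, write $K_*(Z)$ for the $K$-theory of the corresponding subquotient. Let $Z_{\geq k}$, $Z_{\leq k}$ and $Z_k$ be the unions of the cells of the indicated dimensions. Let $F^kK_*(Z)$ consist of the classes which restrict to zero on $Z_{\le k-1}$. Equivalently, these are the classes which come from the open subset $Z_{\ge k}$. Restriction to a closed union of cells preserves $F^k$.

Let $Z'$ be an open union of cells in $Z$, with complement $Z''$. We claim that the boundary map sends $F^kK_*(Z'')$ into $F^{k+1}K_{*+1}(Z')$. By naturality we may replace $Z''$ by $Z''_{\ge k}$. Now restrict the extension to the $k$-skeleton. Its spectrum becomes $Z'_{\le k}\sqcup Z''_k$. Both pieces are open, so the restricted extension is a direct sum and has zero boundary map. This proves the claim.

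Consequently $\partial$ takes its values in $F^n$, which is zero. ∎

## §3. The proofs of the main theorems

In this section $R$ denotes a nuclear $C^*$-algebra containing a nonzero projection $r$, for example $\mathbb C$, $\mathcal K$, $U$ or $\mathcal Z$. We map $K_0(A)$ to $K_0(A\otimes R)$ by $a\mapsto a\otimes r$. This preserves doubly supported classes and classes of nonzero projections. Tensoring with $R$ preserves quotients and increasing unions of ideals.

**Theorem 3.1.** *There are unital $C^*$-algebras $A$ and $B$ with the following properties.*

1. *$A$ is an inductive limit of AH algebras with two-dimensional local spectra.*
2. *$B$ has real rank zero and absorbs $U$. It is an inductive limit of algebras of real rank zero, each of which is a limit of two-dimensional NCCW complexes.*
3. *Neither $A$ nor $B$ is ASH. The same holds for $A\otimes R$ and $B\otimes R$, for every $R$.*

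*In particular, $A$ and $B$ are locally subhomogeneous but not ASH.*

*Proof.* Let $E$ be the unital AF algebra in the proof of Lemma 2.10 for $l=1$. Then $K_0(E)=\Gamma_1$, and $(0,1)$ is the class of a nonzero projection $e$. By (AF1), there is a unital homomorphism $\theta:G^0\to E$ with $\theta_*(\beta)=[e]$. With $D=D^0$ as in 2.7, put
$$M=\{(d,(a_n)_{n\ge0})\in D\oplus\ell^\infty(E):\ a_n\to\theta(d)\}.$$
The elements with $a_n=\theta(d)$ for all $n\ge k$ form a subalgebra isomorphic to $D\oplus E^{\oplus k}$. These subalgebras increase, and their union is dense. Let $A=M$ in Case I, and let $B=M\otimes U$ in Case II. Then (1) and (2) follow from Lemma 2.8.

It remains to show that $M\otimes R$ has no decomposition, in either case. Suppose that it has one. Let $x\in K_0(M\otimes R)$ be the image of $\beta$ under $d\mapsto(d,(\theta(d))_n)\otimes r$. Let $I_k$ be the ideal formed by the first $k$ copies of $E\otimes R$.

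The quotient by $\overline{\bigcup I_k}$ is $D\otimes R$, and there $x$ is doubly supported. By Lemma 2.3(2) and (3), the image of $x$ lies in $N((M\otimes R)/I_k)$ for some $k$. Now pass to the further quotient given by the coordinate $a_k$. We obtain $[e\otimes r]\in N(E\otimes R)$, which contradicts Lemma 2.3(1). ∎

**Remark 3.2.** The algebra $A$ can be chosen of type I. Let $c:Z\to S^2$ be a continuous surjection from the Cantor set. Let $\pi$ be a faithful unital representation of $C(Z)$ of infinite multiplicity on a separable Hilbert space. Then $E=\pi(C(Z))+\mathcal K$ is AF and of type I.

By Paschke duality and the computation of the $K$-homology of $S^2$ [HR], there is a unitary $u$ which commutes with $\pi\circ c^*$ modulo compact operators and has index pairing $\pm1$ with $\beta$. So $\theta=\operatorname{Ad}u\circ\pi\circ c^*$ maps $C(S^2)$ into $E$. Since $c^*\beta=0$, we have $\theta_*(\beta)=\pm[e]$, with $e$ of rank one. The proof above now applies unchanged.

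We next iterate the construction along a tree. Let $\mathbb N=\{0,1,\dots\}$. A *tree* is a nonempty set $S$ of finite sequences of natural numbers which is closed under taking initial segments. It is *ill-founded* if it has an infinite branch. The ill-founded trees form a complete analytic set [Ke, 27.1].

We use the standard Borel space of separable $C^*$-algebras from [FTT]. An algebra is coded by the norms of the $*$-polynomials over $\mathbb Q+i\mathbb Q$ in a generating sequence.

**Theorem 3.3.** *There are Borel maps $S\mapsto A_S$ and $S\mapsto B_S$ from trees to unital $C^*$-algebras with the following properties.*

1. *Every $A_S$ satisfies 3.1(1), and every $B_S$ satisfies 3.1(2).*
2. *If $S$ is ill-founded, then $A_S$ is an AH algebra with two-dimensional local spectra, and $B_S$ is a limit of two-dimensional NCCW complexes.*
3. *If $S$ is well-founded, then neither $A_S$ nor $B_S$ is ASH.*

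*Proof.* **Step 1.** We construct the algebras. Call a finite sequence $s=(s_0,\dots,s_{l-1})$, of length $|s|=l$, *live* if some $t\in S$ of length $l$ satisfies $t_i\le s_i$ for all $i<l$. The live sequences form a tree.

Let $T$ consist of the live sequences $s$ and all their *children* $sn$, $n\in\mathbb N$. The members of $T$ which are not live are called *terminal*. Let $T_s$ be the set of members of $T$ which extend $s$, including $s$ itself. For $s\in T$ of length $l$, put
$$P_s=G^0\oplus\cdots\oplus G^{l-1}\oplus D^l\ \ \text{ if $s$ is live},\qquad P_s=L_l\ \ \text{ if $s$ is terminal}.$$

For $c\in T_s$ we define $\theta_{s,c}:P_s\to P_c$. It is the identity if $c=s$. Otherwise, first include $P_s$ in $G^0\oplus\cdots\oplus G^{|c|-1}$ as the first $|s|+1$ summands, using $D^{|s|}\subset G^{|s|}$. Then include this algebra in $P_c$ if $c$ is live, and apply $\theta_{|c|}$ if $c$ is terminal. These maps are compatible with composition.

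Define $\sigma_s:P_s\to\prod_{c\in T}P_c$ to have component $\theta_{s,c}$ at $c\in T_s$, and $0$ elsewhere. For a finite subtree $T'\subset T$, the span of the $\sigma_s(P_s)$, $s\in T'$, is a subalgebra
$$M(T')\cong\bigoplus_{s\in T'}P_s .$$
It consists of the families $(a_c)$ such that $a_c=\theta_{s,c}(a_s)$ whenever $c\notin T'$ and $s$ is the longest initial segment of $c$ in $T'$. Let $M$ be the closure of the union of the $M(T')$. Put
$$A_S=M^\sim\ \ \text{in Case I},\qquad B_S=M^\sim\otimes U\ \ \text{in Case II}.$$
Each $M(T')$ is a finite direct sum of AF algebras and algebras $D^i$. So (1) follows from Lemma 2.8.

**Step 2.** The two maps are Borel. For each finite sequence $s$, fix dense sequences in the two algebras which can occur as $P_s$. As generators of $M$ take the images under $\sigma_s$ of the appropriate sequence, and $0$ if $s\notin T$. Add the unit and, in Case II, generators of $U$.

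The norm of a given polynomial is computed in $M(T')^\sim$, or in $M(T')^\sim\otimes U$, for a finite $T'$. It depends only on which of finitely many sequences are live. Whether a given sequence is live depends on only finitely many memberships in $S$. So the norm is a locally constant function of $S$.

**Step 3.** Suppose that $M\otimes R$ has a decomposition. We show that $S$ is ill-founded. This proves (3), since ideals of ASH algebras are ASH.

Let $M_s$ be the quotient of $M$ obtained by restriction to $T_s$, and let $\widehat M_s=M_s\otimes R$. For live $s$ and $i\le|s|$, let $x_i\in K_0(\widehat M_s)$ be the image under $\sigma_s$ of the class $\beta$ of the $i$-th summand of $P_s$. For terminal $s$ we have $M_s=L_{|s|}$, and for $i<|s|$ we let $x_i$ be the image of $(0,\delta_i)$. The restriction maps $\widehat M_s\to\widehat M_{sn}$ send $x_i$ to $x_i$.

Call $s\in T$ *good* if $x_i\in N(\widehat M_s)$ for all $i<|s|$. The empty sequence is good. A terminal $s$ is never good. Indeed, $\sum_i x_i$ is then the image of $(0,\mathbf 1)$, which is the class of a nonzero projection, and Lemma 2.3(1) applies.

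Let $s$ be good, and hence live. The kernel of the evaluation $\widehat M_s\to P_s\otimes R$ is the closure of the union of the ideals $\bigoplus_{n<k}\widehat M_{sn}$. The image of $x_{|s|}$ under this evaluation is doubly supported, by Lemma 2.8. So Lemma 2.3(2) and (3) give $x_{|s|}\in N(\widehat M_{sn})$ for all large $n$. The classes $x_i$ with $i<|s|$ belong to $N(\widehat M_{sn})$ for every $n$. Thus $s$ has a good child.

We obtain an infinite sequence $\gamma$ all of whose initial segments are live. The set of $t\in S$ with $t_i\le\gamma_i$ for all $i<|t|$ is then an infinite, finitely branching tree. By König's lemma it has an infinite branch.

**Step 4.** Suppose now that $S$ has an infinite branch $\alpha$. We choose a decomposition of each $P_s$.

For $s\in T$, let $j(s)$ be the least $i<|s|$ with $s_i<\alpha_i$, and let $j(s)=\infty$ if there is none. If $j(s)=\infty$, then $s$ is live. Hence $j(s)<|s|$ for every terminal $s$.

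For each $i$, fix increasing finite-dimensional subalgebras $F^i_m$ with dense union in $G^i$. For $m\geq2$, define the $m$-th *stage* of $P_s$ as follows.

* If $s$ is live and has length $l$, the stage is $C^0\oplus\cdots\oplus C^{l-1}\oplus D^l_m$. Here $C^i=G^i_m$ for $i\ne j(s)$, and $C^i=F^i_m$ for $i=j(s)$.
* If $s$ is terminal, the stage is $L_{|s|,j(s),m}$.

Call a finite subtree $T'\subset T$ *admissible* if, whenever $s\in T'$ and $j(s)=\infty$, it contains all $sn$ with $n<\alpha_{|s|}$. These children have finite $j$, so they impose no further requirement. Hence every finite subtree is contained in an admissible one.

Let $\mathcal C$ consist of the subalgebras $\bigoplus_{s\in T'}C_s\subset M(T')$, where $T'$ is admissible and each $C_s$ is a stage of $P_s$. These are NCCW complexes of dimension at most two. In Case I they are direct sums of matrix algebras over complexes of dimension at most two.

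**Step 5.** We verify the hypothesis of Lemma 2.11. Let $C=\bigoplus_{s\in T'}C_s$, $F$, $F'$ and $\varepsilon$ be given. Choose an admissible $T''\supset T'$ such that $F'$ lies within $\varepsilon/2$ of $M(T'')$.

The component at $s\in T'$ of the inclusion $M(T')\to M(T'')$ is the identity of $P_s$. Its component at $c\in T''\setminus T'$ is $\theta_{s,c}$, where $s$ is the longest initial segment of $c$ in $T'$. This $s$ is live.

Since $T'$ is admissible, $j(c)\ne|s|$. For $i<|s|$, we have $j(c)=i$ if and only if $j(s)=i$. Therefore, for some $m$, the copy of $C_s$ in $G^0\oplus\cdots\oplus G^{|c|-1}$ has its $i$-th component in $G^i_m$ for $i\ne j(c)$, and in $F^i_m$ for $i=j(c)$.

If $c$ is live, it follows that $\theta_{s,c}(C_s)$ is contained in a stage of $P_c$. If $c$ is terminal, Lemma 2.10 gives a homomorphism from $C_s$ into a stage of $P_c$ which is within $\varepsilon$ of $\theta_{s,c}$ on the $s$-components of $F$.

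Together these maps define a homomorphism $\psi$ from $C$ into a member $C'\subset M(T'')$ of $\mathcal C$, with $\|\psi(a)-a\|<\varepsilon$ for $a\in F$. Enlarging the stages, we may assume that $F'$ lies within $\varepsilon$ of $C'$.

By Lemma 2.11, $M$ is a limit of members of $\mathcal C$. This proves (2). ∎

**Corollary 3.4.** *No class of separable $C^*$-algebras which contains the AH algebras and is contained in the ASH algebras is Borel. The class of ASH algebras is complete analytic. So is the class of unital $\mathcal Z$-stable ASH algebras of real rank zero.*

*Proof.* Theorem 3.3 gives Borel reductions of the ill-founded trees to each of these classes. It remains to see that the last two are analytic.

A subalgebra is subhomogeneous exactly when it satisfies a standard polynomial identity. So an algebra is ASH exactly when there is a double sequence of elements whose rows generate increasing subalgebras, with dense union, each satisfying such an identity. Coding elements by rapidly convergent sequences of polynomials makes these requirements Borel in the double sequence. Hence the ASH class is analytic.

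Being unital and having real rank zero are Borel conditions. The condition $A\cong A\otimes\mathcal Z$ is analytic, since it asserts the existence of an isomorphism. ∎

Conditions of the form "for every finite set and every $\varepsilon$ there are finitely many elements satisfying prescribed norm estimates" define Borel classes. So no countable list of such conditions characterizes the ASH algebras, or the AH algebras.

We finally turn to the dimension of the local spectra.

**Theorem 3.5.** *For every $n\ge1$ there is a unital $C^*$-algebra $B_n$ with the following properties.*

1. *$B_n$ absorbs $U$ and has finitely many ideals, each generated by a projection.*
2. *$B_n$ is an inductive limit of NCCW complexes of dimension $n$.*
3. *$B_n$ is not an inductive limit of NCCW complexes of dimension less than $n$.*

*Moreover, $\bigoplus_nB_n$ is a $\mathcal Z$-stable ASH algebra with the ideal property which is not a limit of NCCW complexes of bounded dimension.*

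*Proof.* Apply 2.5 to the $n$-simplex $\Delta$, with barycentric coordinates $t_0,\dots,t_n$, partitioned into its open faces ordered by inclusion. Let $D$ be the resulting algebra, and put $B_n=D\otimes U$. Then (1) and (2) follow from 2.5 and Lemma 2.6.

Let $J_i\subset D$ be the ideal belonging to the faces which contain the vertex $i$. Then $\sum J_i=D$, and $J=\bigcap J_i$ is the ideal belonging to the top face. Choose a rank one projection $e_0\le p^0$ at stage $m_0$. The homomorphism
$$\iota:C(\Delta)\to D,\qquad g\mapsto ge_0,$$
sends $C_0(\{t_i>0\})$ into $J_i$. We claim that $\partial[e_0]$ has infinite order in $K_n(J)$.

First consider the ideals $C_0(\{t_i>0\})$ of $C(\Delta)$. For $k<n$, the ideals $I_k$ and $I_k'$ of 2.12 are cones. Indeed, their spectra have a factor $[0,1)$, given by $t_n$ and by $t_k$ respectively. So all the Mayer–Vietoris maps are isomorphisms, and $\partial[1]$ generates $K_n(C_0(\operatorname{int}\Delta))\cong\mathbb Z$.

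On $C_0(\operatorname{int}\Delta)$, the map $\iota$ is homotopic within $J$ to $g\mapsto ge_1$, where $e_1$ is a rank one subprojection of the projection $p^\sigma$ of the top face. By the proof of Lemma 2.6, this map sends the generator to the Bott class of the first stage of a full corner of $J$. That corner is a matrix algebra over some $G(S^n,y')$. By 2.4 the class has infinite order there, and the claim follows by naturality. Hence $\partial[e_0\otimes1]\ne0$ for the ideals $J_i\otimes U$ of $B_n$.

Suppose that $B_n=\varinjlim C_m$, where the $C_m$ are NCCW complexes of dimension less than $n$. Choose a projection $f_i$ generating $J_i\otimes U$ for each $i$. Lift $e_0\otimes1$ and the $f_i$, up to equivalence, to projections $e'$ and $f_i'$ in some $C_m$. Let $J_i'\subset C_m$ be the ideal generated by $f_i'$. Then $J_i'$ maps into $J_i\otimes U$. Increasing $m$, we may assume that $e'\in\sum J_i'$.

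Lemma 2.13 gives $\partial[e']=0$, and naturality gives $\partial[e_0\otimes1]=0$. This contradiction proves (3).

The same argument applies to any algebra containing $B_n$ as an ideal. This gives the last assertion. ∎
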